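\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\kk{\Bbbk}
\def\one{\mathbf{1}}
\def\cT{\mathcal{T}}
\def\cK{\mathcal{K}}
\def\cC{\mathcal{C}}
\def\cW{\mathcal{W}}
\def\cS{\mathcal{S}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\sB{\mathsf{B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Img}{Im}
\title[Symplectic Banach--Mazur distances are universal]{Symplectic Banach--Mazur distances realize all separable metric spaces}
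\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, for every $n\geq 2$, a metric space embeds isometrically into the space of star-shaped domains in $\C^n$, with either the coarse or the fine symplectic Banach--Mazur distance, if and only if it is separable. This strengthens the quasi-isometric embeddings of $\R^D$ obtained by Usher for the fine distance and by Cristofaro-Gardiner and Hind for the coarse distance in dimension four, and it answers Usher's question about the coarse distance in all dimensions. Our examples are toric domains $U_f$, indexed by the continuous functions on a Cantor set, such that $U_f$ embeds symplectically into $U_g$ only when $f\leq g$, even after stabilization. The obstruction is an intersection theorem for Lagrangian tori, which we prove using the microlocal theory of sheaves.
\end{abstract}
\maketitle
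\tableofcontents

\section{Introduction}

Ostrover and Polterovich proposed measuring the difference between two domains in $\C^n$ by the amount of rescaling needed before each one embeds symplectically into the other. A basic problem about the resulting distances is to describe the metric spaces that they contain. In this paper we solve that problem for star-shaped domains.

We use the definitions of \cite{U}. For $U\subset\C^n$ and $a>0$ put $aU=\{\sqrt a\,z\mid z\in U\}$. Let $\cS_{2n}$ be the set of nonempty bounded open sets $U\subset \C^n$ such that $\overline{aU}\subset U$ whenever $a<1$.

\begin{dfn}
Let $U,V\in\cS_{2n}$. Their \textbf{coarse distance} $d_c(U,V)$ is the infimum of the numbers $a\geq1$ for which there are symplectic embeddings $a^{-1/2}U\hookrightarrow V$ and $a^{-1/2}V\hookrightarrow U$. Their \textbf{fine distance} $d_f(U,V)$ is defined in the same way, except that the images of the two embeddings must contain $a^{-1}V$ and $a^{-1}U$ respectively.
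\end{dfn}

Both $\log d_c$ and $\log d_f$ are pseudometrics, and $d_c\leq d_f$ \cite[Section 2]{U}. Usher proved that $\R^D$ embeds quasi-isometrically into $(\cS_{2n},\log d_f)$ for all $D$ and all $n\geq2$ \cite[Theorem 1.5 and Remark 1.6]{U}, and he left open whether the same is true of $d_c$. Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq2$ and let $(\mathfrak X,\rho)$ be a separable metric space. Then there is a map $\mathcal G\co \mathfrak X\to\cS_{2n}$ such that
\[ \log d_c(\mathcal G(x),\mathcal G(x'))=\log d_f(\mathcal G(x),\mathcal G(x'))=\rho(x,x')\qquad\text{for all }x,x'\in \mathfrak X.\]
Conversely, a metric space that embeds isometrically into $(\cS_{2n},\log d_c)$ or into $(\cS_{2n},\log d_f)$ is separable.
\end{theorem}

The restriction on $n$ is necessary, since on $\cS_2$ both distances depend only on area \cite[Section 1.1]{U}. We obtain Theorem \ref{main} from a family of domains for which the symplectic embedding problem can be solved completely. Write $C(K)$ for the space of continuous real functions on $K$, with the supremum norm.

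\begin{theorem}\label{order}
There are a Cantor set $K$ and, for each $n\geq2$, toric domains $U_f\in\cS_{2n}$ indexed by $f\in C(K)$, with the following properties.
\begin{itemize}
\item[(i)] $U_{f+c}=e^cU_f$ for every constant $c$.
\item[(ii)] If $f\leq g$ then $U_f\subset U_g$.
\item[(iii)] If $U_f\times\C^m$ embeds symplectically into $U_g\times\C^m$ for some $m\geq0$, then $f\leq g$.
\item[(iv)] If $f$ is locally constant then $\partial U_f$ is smooth and transverse to the radial vector field.
\end{itemize}
\end{theorem}

\begin{cor}\label{flats}
For all $n\geq 2$ and $D\geq1$ there is a map from $(\R^D,\|\cdot\|_\infty)$ to the smoothly bounded toric domains in $\cS_{2n}$ that is isometric for both $\log d_c$ and $\log d_f$.
\end{cor}

Smooth boundaries cannot be required in Theorem \ref{main}; see Remark \ref{baire}.

The source of the rigidity in Theorem \ref{order} is an intersection theorem. For $d\geq 0$ let $\mu\co\C^2\times\C^d\to\R^2_{\geq0}$ be the map $(\pi|z_1|^2,\pi|z_2|^2)$. For $p\in \R^2_{\geq0}$ let $|p|=p_1+p_2$, and let $L(p)\subset\C^2$ be the torus on which $\mu=p$. Let $B^{2d}(c)\subset \C^d$ be the closed ball of capacity $c$.

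\begin{theorem}\label{meet}
There are a Cantor set $K$ of rays in $\R^2_{\geq0}$ and a set $\Pi\subset\R^2_{\geq0}$, which is a neighborhood of each of these rays, with the following property. Let $v$ be a point on one of the rays with $|v|\geq1$, let $d\geq0$, and put $Z=L(v)\times B^{2d}(|v|/2)$. If $\psi$ is a compactly supported Hamiltonian diffeomorphism of $\C^2\times\C^d$ with $\mu(\psi(Z))\subset\Pi$, then $\psi(Z)$ intersects $L(v)\times\C^d$.
\end{theorem}

\subsection{Earlier work}
Besides \cite{U}, quasi-flats for the fine distance were constructed by Stojisavljevi\'c and Zhang \cite{SZ} in cotangent bundles of surfaces. The lower bounds in both papers come from filtered symplectic homology and use the extra condition in the definition of $d_f$.

For the coarse distance the closest result is due to Cristofaro-Gardiner and Hind \cite[Theorem 1.2]{CH}, who embed each $\R^D$ quasi-isometrically into $(\cS_4,\log d_c)$. Their constants depend on $D$, and their obstructions are ECH capacities, which are specific to dimension four. Other four-dimensional results on $d_c$ appear in \cite{DGRZ} and \cite{ZZ}. We know of no earlier construction of quasi-flats of arbitrary dimension for $d_c$ when $2n\geq6$.

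Detecting a moment image by the Lagrangian tori that a domain contains is the idea behind the shape invariant of Sikorav \cite{Si} and Eliashberg \cite{E}. In $\C^2$ this can fail badly: $L(1,x)$ can be moved into any ball of capacity greater than $3$, however large $x$ is \cite{HO}. The closest precedents for Theorem \ref{meet} are the recent intersection theorems of Hind and Kerman \cite{HK} and Hind and Zhang \cite{HZ}, which concern tori in four-dimensional polydisks and cylinders and are proved with holomorphic curves. Hind and Zhang also show that $\cS_4$ is not locally compact, and Theorem \ref{main} extends this conclusion to all $n\geq2$. What we need beyond these results is a single region $\Pi$ in which tori of all large sizes are rigid along uncountably many rays, and in which this rigidity survives stabilization.

Our examples have $d_c=d_f$, so they say nothing about the gap between the two distances found in \cite[Theorem 1.4]{U}.

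\subsection{Sketch of the proofs}
The set $\Pi$ is a ``comb'': a thin sector that splits into thinner and thinner sectors as $|p|$ grows. The domain $U_f$ is obtained from a rescaled copy of $\Pi$ by cutting off each ray $\theta\in K$ at $|p|=e^{f(\theta)}$. Given Theorem \ref{meet}, the other results follow by elementary arguments.

To prove Theorem \ref{meet} we put a sheaf $F$ on $\psi(Z)$ and decompose it over the compact set $\Omega=\mu(\psi(Z))$. This lets us say that an open subset of $\Omega$ \emph{carries $F$ at cost $a$}. The whole of $\Omega$ carries $F$ at no cost, while the empty set does not carry $F$ at any cost less than $v_1/2$.

Each branch of the comb comes with two affine functions of integer slope that are nonnegative on the branch and very small on its lower part. These functions generate circle actions, which give morphisms from $F$ to its translates in the manner of Seidel elements \cite{Se}. Suppose that a branch carries $F$ and that $v\notin\Omega$. We show that one of the two morphisms allows us to discard the lower part of the branch at a very small additional cost, so that one of the two branches above it carries $F$. The additional costs are summable and $\Omega$ is bounded. Hence the empty set carries $F$ at a small cost, which is a contradiction.

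Several ingredients are borrowed. The decomposition over the moment plane is the Fourier transform of a quantized torus action, as used by Chiu \cite{C} and B.~Zhang \cite{Z}. The use of torsion to measure energy is due to Tamarkin \cite{T} and Asano and Ike \cite{AI1}, and our sheaf on a circle is an explicit form of the doubling in \cite{AI2}. The construction of $K$ follows that of Kronecker sets in harmonic analysis \cite[Chapter 5]{Ru}.

\subsection{Organization of the paper}
Section \ref{metric} deduces Theorem \ref{main} and Corollary \ref{flats} from Theorem \ref{order}. Section \ref{sheaves} recalls the sheaf theory that we use and sets up the decomposition over the moment plane. Section \ref{test} constructs a sheaf on $Z$ and computes its endomorphisms, and Section \ref{carry} studies the sets that carry it. Section \ref{combs} proves Theorems \ref{meet} and \ref{order}.

\section{Star-shaped domains and separability}\label{metric}

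If $a^{-1/2}U\subset V$ and $a^{-1/2}V\subset U$, then these inclusions are admissible in the definition of $d_f$. Thus
\begin{equation}\label{incl}
a^{-1/2}U\subset V\ \text{ and }\ a^{-1/2}V\subset U\quad\Longrightarrow\quad d_c(U,V)\leq d_f(U,V)\leq a.
\end{equation}

\begin{prop}\label{sep}
The space $\cS_{2n}$ is separable for both $\log d_c$ and $\log d_f$.
\end{prop}

\begin{proof}
Fix $a>1$. For each $U\in\cS_{2n}$ there is a finite union $W$ of balls with rational centers and radii such that $\overline{a^{-1/2}U}\subset W\subset U$. By (\ref{incl}), two domains that admit the same $W$ are at distance at most $a$. So $\cS_{2n}$ is a countable union of sets of diameter at most $\log a$, for every $a>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{flats}, assuming Theorem \ref{order}]
The converse statement in Theorem \ref{main} follows from Proposition \ref{sep}.

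By Theorem \ref{order}, $a^{-1/2}U_f$ embeds into $U_g$ if and only if $f-g\leq\frac12\log a$, and in that case it is contained in $U_g$. Together with (\ref{incl}) this gives
\[ \log d_c(U_f,U_g)=\log d_f(U_f,U_g)=2\|f-g\|_\infty .\]
Hence $f\mapsto U_{f/2}$ is isometric for both distances. Restricting it to the functions that are constant on each set of a partition of $K$ into $D$ nonempty clopen sets proves Corollary \ref{flats}.

It remains to recall the classical fact that $\mathfrak X$ embeds isometrically into $C(K)$. The $1$-Lipschitz functions on $\mathfrak X$ that vanish at a base point form a compact metrizable space under pointwise convergence. This space is therefore the image of a continuous map $\theta\mapsto\varphi_\theta$ defined on $K$. The map sending $x$ to the function $\theta\mapsto\varphi_\theta(x)$ is isometric.
\end{proof}

\begin{remark}\label{baire}
A domain with smooth boundary transverse to the radial vector field has a Lipschitz radial function. By the Arzel\`a--Ascoli theorem and (\ref{incl}), such domains form a countable union of totally bounded sets. By Baire's theorem they contain no isometric copy of an infinite-dimensional Banach space.
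\end{remark}

\section{Sheaves and the moment map}\label{sheaves}

\subsection{Tamarkin categories}
Our coefficient field is $\kk=\Z/2$. We work in unbounded derived categories of sheaves, and all functors are derived. For microsupports $SS$ we follow \cite{KS}. The microsupport estimates that we quote were first stated for bounded complexes, and they hold for unbounded ones by \cite{RS}; see \cite{GV} and \cite{Z} for their use in that setting. In particular, having microsupport in a given closed conic set is preserved by cones, direct sums and products \cite[Proposition 3.4]{GV}.

Let $X$ be a Euclidean space, and let $\star$ denote convolution with proper supports in the variable $t$ on $X\times\R_t$. The \emph{Tamarkin category} $\cT(X)$ is the full subcategory of $D(X\times\R)$ on the objects $F$ for which $F\star\kk_{\{t\geq0\}}\to F$ is an isomorphism \cite{T,GS}. Write covectors as $(x,t;\xi,\tau)$. An object of $\cT(X)$ has microsupport in $\{\tau\geq0\}$, and it vanishes if its microsupport lies in $\{\tau=0\}$. We put
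\[ ss(F)=\overline{\{(x,\xi/\tau)\mid (x,t;\xi,\tau)\in SS(F),\ \tau>0\}}\subset T^*X .\]

Objects on different spaces are pulled back to the product before they are convolved, and we write $\boxtimes$ for this external form of $\star$. We write $\int_x$ for the direct image with proper supports along a variable $x$. A kernel $\cK\in\cT(X\times X)$ acts by $\cK\circ F=\int_{x'}\cK(x,x')\star F(x')$.

For $A\subset X$ locally closed and $g\co X\to\R$ continuous, let $\kk_{A,g}$ be the constant sheaf on $\{x\in A,\ t\geq g(x)\}$, extended by zero, and let $\one_g=\kk_{X,g}$. Then
\[ \kk_{A,g}\star\kk_{A',g'}=\kk_{A\cap A',g+g'} .\]
Suppose that $A\cap A'$ is closed in $A$ and open in $A'$, and that $g\leq g'$ on $A\cap A'$. Then there is a unique morphism $\kk_{A,g}\to\kk_{A',g'}$ that is nonzero on every stalk where both sheaves are nonzero. We call it \emph{canonical}. Identities between canonical morphisms can be checked on stalks. If $g$ is $C^1$ then $ss(\one_g)$ is the graph of $-dg$.

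The functor $T_gF=F\star\one_g$ is the direct image under $(x,t)\mapsto(x,t+g(x))$. For a constant $c\geq0$, the canonical morphism $\one_0\to\one_c$ induces a natural transformation $\tau_c\co F\to T_cF$. We also write $\tau$ for its translates $T_bF\to T_{b+c}F$.

\begin{lemma}\label{nil}
Suppose that $\tau_c$ vanishes on $N\in \cT(X)$ for large $c$. Let $a\geq0$ and $\delta>0$. If $\tau_a\co N\to T_aN$ factors through $\tau\co T_{-\delta}N\to T_aN$, then $\tau_a$ vanishes on $N$.
\end{lemma}

\begin{proof}
Translating the factorization by $-j\delta$ shows that $\tau\co T_{-j\delta}N\to T_aN$ factors through $\tau\co T_{-(j+1)\delta}N\to T_aN$, for each $j\geq0$. The latter is zero for large $j$.
\end{proof}

We need two results from the literature. The first is the quantization theorem of Guillermou, Kashiwara and Schapira \cite[Theorem 3.7, Remark 3.9, Proposition 3.12]{GKS}, in its form for Tamarkin categories \cite{GS}, \cite[Section 3.2]{AI1}. Part (i) is the standard consequence of the uniqueness statement in that theorem. We choose the sign of Hamiltonian vector fields so that (iii) holds as written.

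\begin{theorem}\label{gks}
Let $\Lambda$ be a Euclidean space and $\{\phi_\eta\}_{\eta\in\Lambda}$ a smooth family of Hamiltonian diffeomorphisms of $T^*X$, generated by Hamiltonians supported in a fixed compact set, with $\phi_0$ the identity. The family determines, up to isomorphism, a kernel $\cK\in\cT(\Lambda\times X\times X)$ with the following properties.
\begin{itemize}
\item[(i)] The construction commutes with pullback by smooth maps $(\Lambda',0)\to(\Lambda,0)$. It takes the constant family to the identity kernel, and pointwise composition of families to composition of kernels.
\item[(ii)] The restriction $\cK_\eta$ of $\cK$ to each $\eta\in\Lambda$ acts as an autoequivalence of $\cT(X)$, and $ss(\cK_\eta\circ F)=\phi_\eta(ss(F))$.
\item[(iii)] If $\Lambda=\R^2$ and $\phi_\eta$ is the joint flow of a commuting pair $H=(H_1,H_2)$, then the $d\eta$-component $\eta^*$ of every covector in $SS(\cK\circ F)$ lies in $-\tau H(ss(F))$.
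\end{itemize}
\end{theorem}

The second is Tamarkin's estimate for direct images along a vector space \cite[Corollary 3.4]{T}, \cite[Theorem 1.16]{GS}. It says that every covector in $SS(\int_\eta N)$ is a limit of the $(x,t;\xi,\tau)$-components of covectors in $SS(N)$ for which $\eta^*\to0$. For $N\in\cT(\R^2_\eta\times X)$ and $\delta>0$ it follows that
\begin{equation}\label{vanish}
SS(N)\subset\{\|\eta^*\|\geq\delta\tau\}\quad\Longrightarrow\quad \textstyle\int_\eta N=0 .
\end{equation}

\subsection{Decomposition over the moment plane}
Let $X=\R^{2+d}$ and identify $T^*X$ with $\C^2\times\C^d$. Call a function on $\R^2$ \emph{integral affine} if it has the form $\ell(p)=\gamma\cdot p+c$ with $\gamma\in\Z^2$ and $c\in\R$.

\begin{prop}\label{action}
Let $Z\subset\mu^{-1}(v)$ be compact, let $F_0\in\cT(X)$ have $ss(F_0)\subset Z$, let $\psi$ be a compactly supported Hamiltonian diffeomorphism of $T^*X$, and put $\Omega=\mu(\psi(Z))$. Then there are:
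\begin{itemize}
\item an object $F$, which is the image of $F_0$ under an autoequivalence of $\cT(X)$ that commutes with $T_c$ and $\tau_c$, and
\item a bifunctor $\cT(\R^2)\times\cT(X)\to\cT(X)$, written $(G,N)\mapsto G\cdot N$, which is exact and commutes with $T_c$ and $\tau_c$ in each variable,
\end{itemize}
such that the following hold.
\begin{itemize}
\item[(i)] $G\cdot(G'\cdot F)\cong(G\star G')\cdot F$, naturally in $G'$.
\item[(ii)] $G\cdot F=0$ if $G$ restricts to zero on $\Omega\times\R$.
\item[(iii)] $\one_\ell\cdot F\cong T_{\ell(v)}F$ for every integral affine $\ell$.
\end{itemize}
\end{prop}

\begin{proof}
Choose a ball $B$ about the origin containing $Z$ and the support of a Hamiltonian isotopy $\{\psi_r\}_{r\in\R}$ from $\psi_0=\mathrm{id}$ to $\psi_1=\psi$. Let $\Psi$ be the kernel of this isotopy at $r=1$, and put $F=\Psi\circ F_0$. Let $H=\kappa\mu$, where $\kappa$ is a compactly supported function of $|z|^2$ that equals $1$ near $B$. The components of $H$ commute. Let $\phi_\eta$ be their joint flow and $\cK$ its kernel, and define
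\[ G\cdot N=\int_{p,\eta}G(p)\star\one_{-\eta\cdot p}\star(\cK\circ N)(\eta)\,[2].\]
A closed half-plane has no compactly supported cohomology, so
\begin{equation}\label{delta}
\textstyle\int_p\one_{\eta\cdot p}\,[2]\cong\kk_{\{\eta=0\},0}.
\end{equation}

(i) By Theorem \ref{gks}(i) we have $\cK_\eta\circ\cK_{\eta'}\cong\cK_{\eta+\eta'}$ as kernels over $\R^2\times\R^2$. Substituting $\eta''=\eta+\eta'$ gives
\[ G\cdot(G'\cdot F)\cong\int_{p,p',\eta,\eta''}G(p)\star G'(p')\star\one_{\eta\cdot(p'-p)}\star\one_{-\eta''\cdot p'}\star(\cK\circ F)(\eta'')\,[4].\]
By (\ref{delta}), integration in $\eta$ restricts the integrand to $p=p'$ and leaves $(G\star G')\cdot F$.

(ii) We have $G\cdot F=\int_pG\star\hat F$, where $\hat F=\int_\eta T_{-\eta\cdot p}(\cK\circ F)[2]$. Since $ss(F)\subset\psi(Z)\subset B$, we have $H(ss(F))\subset\Omega$. For fixed $p$, Theorem \ref{gks}(iii) then shows that the covectors in the microsupport of $T_{-\eta\cdot p}(\cK\circ F)$ satisfy $\eta^*\in\tau(p-\Omega)$. So by (\ref{vanish}), $\hat F$ restricts to zero over each $p\notin\Omega$. Hence $G\star\hat F=0$.

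(iii) We may assume that $\ell(p)=\gamma\cdot p$. Then $\one_\ell\cdot F\cong\cK_\gamma\circ F$ by (\ref{delta}). The map $\phi_\gamma$ is the identity on $B$, so it commutes with every $\psi_r$. Thus the family $(s,r)\mapsto\phi_{s\gamma}\psi_r\phi_{-s\gamma}\psi_r^{-1}$ is the identity on $\{r=0\}\cup\{s=1\}$. Pull its kernel back along a smooth path in this set from $(0,0)$ to $(1,1)$. Theorem \ref{gks}(i) then gives $\cK_\gamma\circ\Psi\cong\Psi\circ\cK_\gamma$.

Finally $H=v$ on $ss(F_0)$, so the microsupport of $T_{-\eta\cdot v}(\cK\circ F_0)$ lies in $\{\eta^*=0\}$. This object is therefore constant in $\eta$ \cite[Proposition 5.4.5]{KS}, whence $\cK_\gamma\circ F_0\cong T_{\gamma\cdot v}F_0$. Applying $\Psi$ completes the proof.
\end{proof}

\section{Test sheaves}\label{test}

This section constructs the sheaf to which Proposition \ref{action} will be applied. Only the following statement is used later.

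\begin{prop}\label{testsheaf}
Let $v=(v_1,v_2)$, put $h=v_1/2$ and $\lambda=v_2-v_1$, and assume that $0<100v_1\leq\lambda$. For arbitrarily large $d$ there are an object $F_0\in\cT(\R^{2+d})$ and a closed discrete set
\[ \Sigma\subset[-h,4h]+\tfrac\lambda2\Z,\qquad \Sigma\cap(0,h)=\varnothing,\]
such that the following hold, where $V(c)=\Hom(F_0,T_cF_0)$.
\begin{itemize}
\item[(i)] $ss(F_0)\subset L(v)\times B^{2d}(|v|/2)$, and $\tau_h$ vanishes on $F_0$.
\item[(ii)] If $c\leq c'$ and $(c,c']\cap\Sigma=\varnothing$, then $\tau\co V(c)\to V(c')$ is an isomorphism.
\item[(iii)] If $0\leq c<h$, then $\tau_c\neq0$ and $V(c)=\{0,\tau_c\}$.
\end{itemize}
\end{prop}

For $a>0$ let $\sB_a=\kk_{[-a,0)}[1]\in\cT(\mathrm{pt})$, the cone of $\one_{-a}\to\one_0$. The complex $\RHom(\one_0,\one_c)$ is $\kk$ for $c\geq0$ and is zero otherwise. Also $\tau_b$ vanishes on $\sB_a$ when $b\geq a$. Hence
\begin{equation}\label{bars}
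\begin{gathered}
\RHom(\one_0,T_c\sB_a)=\begin{cases}\kk&\text{if }0\leq c<a,\\0&\text{otherwise,}\end{cases}\\
\sB_a\star\sB_b\cong\sB_a\oplus T_{-b}\sB_a[1]\quad\text{if }b\geq a.
\end{gathered}
\end{equation}

Suppose that $S\in\cT(\R^m_x)$ is supported over a compact subset of $\R^m$, and that $N,N'\in\cT(Y)$. Applying $T_{-g}$ and then the adjunction between inverse and direct image gives
\begin{equation}\label{adj}
\RHom(\one_g\boxtimes N,\,S\boxtimes N')\cong\RHom\big(N,\,(\textstyle\int_xT_{-g}S)\boxtimes N'\big).
\end{equation}
This is natural in $N'$. For $g\leq g'$, the canonical morphism $\one_g\to\one_{g'}$ corresponds on the right to the induced morphism $T_{-g'}S\to T_{-g}S$.

\subsection{Circles}
Fix $a>0$. Let $r=\sqrt{2a/\pi}$ be the radius of the circle of area $2a$, and put
\[ \varphi_a(x)=\varphi(x)=\int_0^x\sqrt{\max\{r^2-s^2,0\}}\,ds .\]
This function is $C^1$ and nondecreasing, and it equals $\pm a/2$ for $\pm x\geq r$. Define a complex of sheaves $\cC_a$ on $\R_x\times\R_t$ by
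\[ \cC_a^j=\one_{ja+\varphi}\oplus\one_{ja-\varphi}\quad(j\in\Z),\qquad \partial=\begin{pmatrix}1&1\\1&1\end{pmatrix},\]
where each entry is the canonical morphism. These morphisms exist because $2|\varphi|\leq a$, and $\partial^2=0$ because $\kk$ has characteristic two.

There are Mayer--Vietoris sequences
\[ 0\to\one_{ja-|\varphi|}\to\cC_a^j\to\one_{ja+|\varphi|}\to0,\]
and $\partial$ is the composition $\cC_a^j\to\one_{ja+|\varphi|}\to\one_{(j+1)a-|\varphi|}\to\cC_a^{j+1}$. So the $j$th cohomology sheaf of $\cC_a$ is $T_{ja}D$, where
\[ D=\ker(\one_{|\varphi|}\to\one_{a-|\varphi|})=\kk_{\{|\varphi|\leq t<a-|\varphi|\}} .\]
In particular $\cC_a$ is supported over $[-r,r]$.

Let $\varpi$ be the endomorphism of the graded sheaf $\cC_a$ that projects to the first summand in even degrees and to the second in odd degrees. Multiplying matrices gives
\begin{equation}\label{htpy}
\partial\varpi+\varpi\partial=\tau_a\co\ \cC_a^j\to T_a\cC_a^j=\cC_a^{j+1}.
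\end{equation}
Thus $\tau_a$ vanishes on $\cC_a$ in $\cT(\R)$.

\begin{lemma}\label{kunneth}
Let $M_a=\bigoplus_{j\in\Z}T_{ja}\sB_a[-j]$. For $N,N'\in\cT(Y)$ there is an isomorphism, natural in $N'$,
\[ \RHom(\cC_a\boxtimes N,\,\cC_a\boxtimes N')\cong\RHom(N,\,M_a\boxtimes N').\]
\end{lemma}

\begin{proof}
Let $g$ be one of the functions $\pm\varphi$, $\pm|\varphi|$, plus a constant. Then $\varphi-g$ is nondecreasing and $-\varphi-g$ is nonincreasing. We compute $\int_xT_{-g}\cC_a$ after restricting every term to $[-r,r]$. The fibers of the supports are then compact intervals or empty. Since the direct image has finite cohomological dimension, it can be computed term by term. The result is the complex with terms
\[ \one_{ja-a/2-g(-r)}\oplus\one_{ja-a/2-g(r)}\]
and with the same matrix as its differential. We draw three conclusions.
\begin{itemize}
\item[(a)] If $g=\pm\varphi$, this complex is acyclic, since each stalk has the form $\cdots\to\kk^2\to\kk^2\to\kk\to0$.
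\item[(b)] The functions $|\varphi|$ and $a-|\varphi|$ agree at $\pm r$, so the morphism between the corresponding complexes is an isomorphism.
\item[(c)] If $g=-|\varphi|$, the terms are $\one_{ja}\oplus\one_{ja}$. In the basis $(1,0),(1,1)$ the complex splits into the two-term complexes $\one_{ja}\to\one_{(j+1)a}$, so it is $M_a$.
\end{itemize}

Call $S\in\cT(\R)$ \emph{null} if $\RHom(S\boxtimes N,\cC_a\boxtimes N')=0$ for all $N$ and $N'$. Null objects are closed under shifts, cones, direct sums and the functors $T_c$, and hence under sequential homotopy colimits. By (\ref{adj}), (a) says that every $\cC_a^j$ is null, and (b) says that $D$ is null.

Let $\cC_a^{\geq0}$ be the subcomplex of terms of nonnegative degree, and consider the inclusions
\[ \one_{-|\varphi|}\to\ker(\partial|_{\cC_a^0})\to\cC_a^{\geq0}\to\cC_a .\]
The first has cone $D$. The cone of the second is the homotopy colimit of its canonical truncations, each of which is a finite extension of shifted translates of $D$. The cone of the third is the homotopy colimit of its bounded subcomplexes of terms in degrees $-j,\ldots,-1$, each of which is a finite extension of shifted terms of $\cC_a$. So all three cones are null, and we may replace $\cC_a$ by $\one_{-|\varphi|}$ in the first argument of $\RHom$. The lemma now follows from (\ref{adj}) and (c).
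\end{proof}

\subsection{Products}
We now prove Proposition \ref{testsheaf}. Put $h_1=h$ and $h_2=v_2/2$, so that $h_2-h_1=\lambda/2\geq100h$. The multiples of $h$ meet every half-open interval of length $h$. So there are arbitrarily large $d\geq1$ for which
\[ dh\equiv\rho \pmod{\tfrac\lambda2}\qquad\text{with }h\leq\rho<2h .\]
Fix such a $d$ and put $R=\rho+2h$. On $\R^d$ let $\zeta(x)=R\max\{1-|x|^2/R,0\}^2$ and $\cW=\kk_{\{0\leq t<\zeta(x)\}}$, so that there is a triangle $\cW\to\one_0\to\one_\zeta\to\cW[1]$. Define
\[ \cQ=\cC_{h_1}\boxtimes\cC_{h_2},\qquad\cP=\cQ\boxtimes\cW .\]
Convolution has finite cohomological dimension, so $\cQ$ is represented by the direct sum total complex with terms $\cQ^{j_1,j_2}=\cC_{h_1}^{j_1}\boxtimes\cC_{h_2}^{j_2}$.

The object $\cP$ is built by direct sums, cones and homotopy limits and colimits from sheaves $\one_g$. Here $g$ is, up to a constant, $\pm\varphi_{h_1}\pm\varphi_{h_2}$ or $\pm\varphi_{h_1}\pm\varphi_{h_2}+\zeta$. Over the support of $\cC_{h_i}$, the graphs of $\pm d\varphi_{h_i}$ form the circle of area $v_i$. Over the support of $\cW$ we have $|x|^2\leq R$ and $|d\zeta|^2\leq3R$, and $4\pi R<26v_1<|v|/2$. It follows that $ss(\cP)\subset L(v)\times B^{2d}(|v|/2)$. By (\ref{htpy}), $\tau_h$ vanishes on $\cP$. So every direct summand of $\cP$ satisfies (i).

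\begin{lemma}\label{endP}
There is a set $\Sigma$ as in Proposition \ref{testsheaf} such that $V_{\cP}(c)=\Hom(\cP,T_c\cP)$ has property (ii). Moreover $\dim V_{\cP}(0)=2$.
\end{lemma}

\begin{proof}
Two applications of Lemma \ref{kunneth} give $V_{\cP}(c)=\Hom(\cW,\cW\boxtimes T_cM)$, where $M=M_{h_1}\star M_{h_2}$. By (\ref{bars}), $M$ is the direct sum of two copies of
\[ \bigoplus_{j_1,j_2\in\Z}T_{j_1h_1+j_2h_2}\sB_h[-j_1-j_2].\]
For $0\leq t<R$ the set $\{\zeta>t\}$ is an open ball, and for $0<t\leq R$ the set $\{\zeta\geq t\}$ is a closed ball or a point. Therefore
\[ \textstyle\int_x\cW=\kk_{[0,R)}[-d]=T_R\sB_R[-d-1],\qquad\int_xT_{-\zeta}\cW=\kk_{[-R,0)}=\sB_R[-1].\]
Every morphism from the second object to the first is zero, since it is a negative $\mathrm{Ext}$ class between sheaves. So the triangle for $\cW$ and (\ref{adj}) give short exact sequences, compatible with the maps $\tau$,
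\[ 0\to\Hom(\one_0,T_{c+R}M\star\sB_R[-d-1])\to V_{\cP}(c)\to\Hom(\one_0,T_cM\star\sB_R)\to0 .\]

By (\ref{bars}) again, the two outer terms together involve the summands
\[ T_{c+s+j_1h_1+j_2h_2}\sB_h[m-j_1-j_2],\]
each occurring twice, where $(s,m)$ is one of $(0,0)$, $(-R,1)$, $(R,-d-1)$, $(0,-d)$. These sums are locally finite in each degree, so they are also products. Such a summand contributes one dimension when $j_1+j_2=m$ and $c\in[b,b+h)$, where $b=-s-mh-j_2\lambda/2$. Otherwise it contributes nothing.

Modulo $\lambda/2$, the four values of $b$ are $0$, $\rho+h$, $-h$ and $\rho$. Let $\Sigma$ be the set of all the endpoints $b$ and $b+h$. It is closed and discrete, lies in $[-h,4h]+\frac\lambda2\Z$, and misses $(0,h)$. Property (ii) holds for the outer terms, and hence for $V_{\cP}$ by the five lemma. Only the two intervals with $b=0$ contain $0$.
\end{proof}

To get from dimension two to dimension one we split $\cP$. Let $\varpi_1,\varpi_2$ be the operator $\varpi$ acting on the two factors of $\cQ$. Let $\beta$ be the chain map given by
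\[ \tau_{h_2-h_1}\co\ \cQ^{j_1,j_2}\to T_{h_2-h_1}\cQ^{j_1,j_2}=\cQ^{j_1-1,j_2+1},\]
and put $e=\varpi_2+\beta\varpi_1$. By (\ref{htpy}), the commutators of $\varpi_2$ and of $\beta\varpi_1$ with the differential both equal $\tau_{h_2}\co\cQ^{j_1,j_2}\to\cQ^{j_1,j_2+1}$. So $e$ is a chain map. Since $\beta$ changes the parities of $j_1$ and $j_2$, we have $\varpi_i\beta=\beta(1+\varpi_i)$, and therefore
\[ e^2=\varpi_2+\beta(1+\varpi_2)\varpi_1+\beta\varpi_1\varpi_2+\beta^2(1+\varpi_1)\varpi_1=e .\]

Put $F_0=\Img(e)\boxtimes\cW$. The identifications $T_{h_2}\cQ^{j_1,j_2}=\cQ^{j_1,j_2+1}$ define an isomorphism $T_{h_2}\cQ\cong\cQ[1]$ that exchanges $e$ and $1+e$. Hence
\[ \cP\cong F_0\oplus T_{h_2}F_0[-1].\]
Since $\dim V_{\cP}(0)=2$, both summands are nonzero and $\Hom(F_0,F_0)=\kk$. The system $V$ is a direct summand of $V_{\cP}$, so it has property (ii). Property (iii) follows because $\Sigma\cap(0,h)=\varnothing$. This proves Proposition \ref{testsheaf}.\qed

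\section{Carriers}\label{carry}

Fix $v$, $d$, $F_0$ and $\Sigma$ as in Proposition \ref{testsheaf}. Let $Z=L(v)\times B^{2d}(|v|/2)$, let $\psi$ be a compactly supported Hamiltonian diffeomorphism, and let $\Omega$ and $F$ be as in Proposition \ref{action}. For $A\subset\Omega$ locally closed and $g$ continuous on $\R^2$, put
\[ E_A(g)=\kk_{A,g}\cdot F .\]
Morphisms between these objects that are induced by canonical morphisms are again called canonical. We record the properties that we will use.

\begin{itemize}
\item[(E1)] We have $E_A(g+c)=T_cE_A(g)$, and the canonical morphism $E_A(g)\to E_A(g+c)$ is $\tau_c$. It vanishes for $c\geq h$.
\item[(E2)] For $\ell$ integral affine, $E_\Omega(\ell)\cong T_{\ell(v)}F$. This follows from Proposition \ref{action}(ii) and (iii). In particular $E_\Omega(0)\cong F$, and there are isomorphisms
\[ \Hom(E_\Omega(0),E_\Omega(\ell+c))\cong V(\ell(v)+c)\qquad(c\in\R)\]
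that are compatible with the maps $\tau$.
\item[(E3)] The functor $\kk_{A,g}\cdot(-)$ takes $E_{A'}(g')$ to $E_{A\cap A'}(g+g')$, and it takes canonical morphisms to canonical morphisms. This follows from Proposition \ref{action}(i).
\end{itemize}
If $u$ is any morphism between objects of the form $E_{A'}(g')$, we write $u_A$ for its image under $\kk_{A,0}\cdot(-)$.

\begin{dfn}
Let $a\geq0$. An open subset $O$ of $\Omega$ \textbf{carries $F$ at cost $a$} if there is a morphism $s\co E_\Omega(0)\to E_O(a)$ whose composition with the canonical morphism $E_O(a)\to E_\Omega(a)$ is $\tau_a$.
\end{dfn}

This property is preserved when $O$ or $a$ is enlarged.

\begin{lemma}\label{rules}\leavevmode
\begin{itemize}
\item[(i)] $\Omega$ carries $F$ at cost $0$, and $\varnothing$ does not carry $F$ at any cost $a<h$.
\item[(ii)] If $A\subset\Omega$ is closed and $\tau_a$ vanishes on $E_A(0)$, then $\Omega\setminus A$ carries $F$ at cost $a$.
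\item[(iii)] If $O$ and $O'$ carry $F$ at costs $a$ and $a'$, then $O\cap O'$ carries $F$ at cost $a+a'$.
\item[(iv)] If a finite disjoint union of open sets carries $F$ at cost $a<h$, then one of these sets carries $F$ at the same cost.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because $\tau_a\neq0$ for $a<h$. In (ii), the composition $E_\Omega(0)\to E_\Omega(a)\to E_A(a)$ factors through $\tau_a\co E_A(0)\to E_A(a)$, so it is zero. Now use the triangle $E_{\Omega\setminus A}(a)\to E_\Omega(a)\to E_A(a)$.

For (iii), let $s$ and $s'$ be the given morphisms. Applying $\kk_{O,a}\cdot(-)$ to $s'$ gives $s''\co E_O(a)\to E_{O\cap O'}(a+a')$. By (E3), the composition of $s''$ with the canonical morphism to $E_O(a+a')$ is canonical. Hence $s''s$ lifts $\tau_{a+a'}$.

In (iv), $E_O(a)$ is the direct sum of the objects $E_{O_i}(a)$. So $\tau_a$ is a sum of elements of $V(a)$, the $i$th of which factors through $E_{O_i}(a)\to E_\Omega(a)$. Since $V(a)=\{0,\tau_a\}$ and $\tau_a\neq0$, one of these elements equals $\tau_a$.
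\end{proof}

The next lemma is the main step in the proof of Theorem \ref{meet}. The cost $a$ enters its conclusions with coefficient one, which is what allows us to apply it any number of times. Sets such as $\{\ell>b\}$ are understood as subsets of $\Omega$.

\begin{lemma}\label{key}
Suppose that $O$ carries $F$ at cost $a$ by means of $s$, and that $\ell$ is integral affine with $\ell\geq0$ on $O$. Let
\[ u\co E_\Omega(0)\xrightarrow{\ s\ }E_O(a)\longrightarrow E_\Omega(a+\ell)\]
be the composition of $s$ with the canonical morphism.
\begin{itemize}
\item[(i)] Let $b\geq0$. If either $u=0$ or $[\ell(v)-b,\ell(v)+a]\cap\Sigma=\varnothing$, then $\{\ell>b\}$ carries $F$ at cost $a+b$.
\item[(ii)] Suppose that $u\neq0$, that $\ell(v)>0$, and that $a+\ell(v)<h$. Then for $0<\delta<\ell(v)$ the set $\{|\ell-\ell(v)|<\delta\}$ carries $F$ at cost $2(a+\ell(v))$.
\end{itemize}
\end{lemma}

\begin{proof}
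(i) Let $A=\{\ell\leq b\}$. We claim that the composition
\begin{equation}\label{comp}
E_A(0)\xrightarrow{\ u_A\ }E_A(a+\ell)\longrightarrow E_A(a+b)
\end{equation}
is $\tau_{a+b}$. Indeed, by (E3) it is $s_A$ followed by the canonical morphism $E_{A\cap O}(a)\to E_A(a+b)$. The latter factors through $E_A(a)$, and $s_A$ lifts $\tau_a$. This proves the claim. If $u=0$ we are done by Lemma \ref{rules}(ii).

In the other case, since $\Sigma$ is closed, there is $\delta>0$ such that $\Sigma$ misses $(\ell(v)-b-\delta,\ell(v)+a]$. By (E2) and Proposition \ref{testsheaf}(ii), $u$ factors through the canonical morphism $E_\Omega(\ell-b-\delta)\to E_\Omega(a+\ell)$. So (\ref{comp}) factors through the canonical morphism $E_A(\ell-b-\delta)\to E_A(a+b)$. On $A$ we have $\ell-b-\delta\leq-\delta$, so this factors in turn through $\tau\co E_A(-\delta)\to E_A(a+b)$. By Lemma \ref{nil}, $\tau_{a+b}$ vanishes on $E_A(0)$, and Lemma \ref{rules}(ii) applies.

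(ii) Write $a'=a+\ell(v)$ and $\ell'=\ell-\ell(v)$. The interval $[\delta,a']$ misses $\Sigma$. So (i), with $b=\ell(v)-\delta$, shows that $\{\ell'>-\delta\}$ carries $F$ at cost $a'$. By Lemma \ref{rules}(iii), it remains to prove the same for $\{\ell'<\delta\}$.

By (E2) there is an isomorphism $\sigma\co E_\Omega(0)\to E_\Omega(\ell')$. Both $u$ and $\tau_{a'}\sigma$ are nonzero elements of a group isomorphic to $V(a')=\kk$, so they are equal. Let $A=\{\ell'\geq\delta\}$ and $N=E_A(\ell')$. Since $\ell\geq0$ on $A$, the canonical morphism $E_{A\cap O}(a)\to E_A(a+\ell)$ factors through $E_A(a)$. Hence $u_A$ is the canonical morphism $E_A(0)\to E_A(a+\ell)=T_{a'}N$. As $\ell'-\delta\geq0$ on $A$, it factors through $\tau\co T_{-\delta}N\to T_{a'}N$.

The same is then true of $u_A\sigma_A^{-1}$, which is $\tau_{a'}\co N\to T_{a'}N$. By Lemma \ref{nil}, $\tau_{a'}$ vanishes on $N\cong E_A(0)$. Lemma \ref{rules}(ii) finishes the proof.
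\end{proof}

\section{Combs}\label{combs}

\subsection{Construction}
Let $\Delta=\{p\in\R^2_{\geq0}\mid |p|=1\}$. We identify a number $y\geq0$ with the ray $\{\lambda(y,1+y)\mid\lambda\geq0\}$, and also with the point where this ray meets $\Delta$. On this ray $\lambda=p_2-p_1$. For a set $I$ of such numbers, let $\Gamma(I)$ be the union of the corresponding rays. Put
\[ \ep=10^{-5},\qquad\ep_k=2^{-k}\ep .\]

We will choose, for every finite binary word $w$, a compact interval $I_w\subset(\frac1{200},\frac1{100})$ with nonempty interior, together with integers $m_w^+>0>m_w^-$ and $q_w^\pm$. If $w$ has length $k$, we require the following, for both signs.
\begin{itemize}
\item[(C1)] $I_w$ has length at most $2^{-k}$, and $I_{w0}$ and $I_{w1}$ are disjoint subsets of its interior.
\item[(C2)] $0<m_w^\pm y-q_w^\pm<\ep_k$ for all $y\in I_w$.
\item[(C3)] $m_w^\pm y\in\Z+(\frac15,\frac3{10})$ for all $y\in I_{w'}$, whenever $w'\neq w$ also has length $k$.
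\end{itemize}

We proceed by induction on $k$. For each $w$ of length $k$, pick a point $y_w$ in the interior of the parent interval, or in $(\frac1{200},\frac1{100})$ if $k=0$. Do this so that $1$ and the $2^k$ numbers $y_w$ are linearly independent over $\Q$. By Kronecker's theorem, the positive multiples of the vector $(y_w)_w$ are dense in $(\R/\Z)^{2^k}$, and so are its negative multiples. We can therefore choose the integers so that (C2) and (C3) hold at the points $y_w$ and $y_{w'}$. Then take each $I_w$ to be a sufficiently small interval around $y_w$.

Let $K_k$ be the union of the $I_w$ over words of length $k$. Then $K=\bigcap_kK_k$ is a Cantor set. For $w$ of length $k$, define integral affine functions
\[ \ell_w^\pm(p)=\ep_k+m_w^\pm p_1-q_w^\pm(p_2-p_1).\]
At $p=\lambda(y,1+y)$ their values are $\ep_k+\lambda(m_w^\pm y-q_w^\pm)$. By (C2) we have $q_w^+/m_w^+<y_w<q_w^-/m_w^-$, so the linear parts of $\ell_w^+$ and $\ell_w^-$ are independent. Also by (C2),
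\begin{equation}\label{small}
0<\ell_w^\pm(p)\leq(1+|p|)\ep_k\qquad\text{for }p\in\Gamma(I_w).
\end{equation}
Choose $0<\ep_*\leq\frac12$ so small that the two functions attached to the empty word satisfy
\begin{equation}\label{base}
0\leq\ell_\varnothing^\pm(p)\leq2\ep_0\qquad\text{for }p\in\R^2_{\geq0}\text{ with }|p|\leq\ep_* .
\end{equation}
The \emph{comb} is
\[ \Pi=\{p\in\R^2_{\geq0}\mid |p|\leq\ep_*\}\cup\bigcup_{k\geq0}\{p\in\Gamma(K_k)\mid |p|\leq k+1\}.\]
It is a neighborhood of $\Gamma(K)$ in $\R^2_{\geq0}$.

\subsection{Proof of Theorem \ref{meet}}
Write $v=\lambda(y,1+y)$ with $y\in K$, and put $h=v_1/2$. The hypothesis of Proposition \ref{testsheaf} holds, and
\[ 1\leq|v|\leq2\lambda,\qquad \lambda/400\leq h\leq\lambda/200 .\]
We may increase $d$, by replacing $\psi$ with a compactly supported Hamiltonian diffeomorphism that agrees with $\psi\times\mathrm{id}$ on a large ball. This does not change $\Omega=\mu(\psi(Z))$. So we may assume that we are in the setting of Section \ref{carry}. We are given that $\Omega\subset\Pi$, and we suppose for a contradiction that $v\notin\Omega$.

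Put $O_\varnothing=\Omega$, and for $w$ of length $k\geq1$ put
\[ O_w=\{p\in\Omega\cap\Gamma(I_w)\mid |p|>k\}.\]
For fixed $k\geq1$ these sets are disjoint and relatively closed in $\Omega\cap\{|p|>k\}$. By the definition of $\Pi$ they cover that set. Hence they are open in $\Omega$. Put
\[ b_k=(k+2)\ep_k,\qquad a_k=b_0+\cdots+b_{k-1},\]
so that $a_0=0$ and $a_k<6\ep\leq12\ep\lambda$.

We claim that for every $k$ there is a word $w$ of length $k$ such that $O_w$ carries $F$ at cost $a_k$. This suffices: $\Omega$ is bounded, so $O_w$ is empty for large $k$, which contradicts Lemma \ref{rules}(i). The claim holds for $k=0$. Assume that it holds for a word $w$ of length $k$. By (\ref{small}) and (\ref{base}), both functions $\ell_w^\pm$ are nonnegative on $O_w$, so Lemma \ref{key} applies to them with $a=a_k$. Let $u^\pm$ be the resulting morphisms.

\smallskip
\emph{Step 1. For one of the functions $\ell=\ell_w^\pm$, the set $\{\ell>b_k\}$ carries $F$ at cost $a_{k+1}$.}

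Suppose first that $y\notin I_w$, and take $\ell=\ell_w^+$. By (C3) we have $\ell(v)-\ep_k\in\lambda\Z+(\frac\lambda5,\frac{3\lambda}{10})$. The interval $[\ell(v)-b_k,\ell(v)+a_k]$ lies within $14\ep\lambda$ of this point. On the other hand, $\Sigma$ lies within $4h\leq\lambda/50$ of $\frac\lambda2\Z$. So the interval misses $\Sigma$, and Lemma \ref{key}(i) gives the assertion.

Suppose next that $y\in I_w$. By (\ref{small}) we have $0<\ell_w^\pm(v)\leq4\ep\lambda$, and so $a_k+\ell_w^\pm(v)\leq16\ep\lambda<h$. Assume that $u^+$ and $u^-$ are both nonzero. Then by Lemmas \ref{key}(ii) and \ref{rules}(iii), for all small $\delta>0$ the set
\[ \{|\ell_w^+-\ell_w^+(v)|<\delta\}\cap\{|\ell_w^--\ell_w^-(v)|<\delta\}\]
carries $F$ at cost $64\ep\lambda<h$. But this set is empty for small $\delta$, because the linear parts of $\ell_w^\pm$ are independent and $v$ is not in the compact set $\Omega$. This contradicts Lemma \ref{rules}(i). So one of $u^\pm$ is zero, and Lemma \ref{key}(i) again gives the assertion.

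\smallskip
\emph{Step 2. One of $O_{w0}$ and $O_{w1}$ carries $F$ at cost $a_{k+1}$.}

Let $W=\{\ell>b_k\}$ be the set from Step 1. By (\ref{small}), the points of $W\cap\Gamma(I_w)$ have $|p|>k+1$, so they lie in $O_{w0}\cup O_{w1}$. Thus $W$ is the disjoint union of the three open sets
\[ W\cap O_{w0},\qquad W\cap O_{w1},\qquad W\setminus\Gamma(I_w).\]
By Lemma \ref{rules}(iv), one of them carries $F$ at cost $a_{k+1}$.

The third set is disjoint from $O_w$. This is clear for $k\geq1$, and for $k=0$ the third set is empty by (\ref{base}). If it carried $F$ at cost $a_{k+1}$, then by Lemma \ref{rules}(iii) the empty set would carry $F$ at cost $a_k+a_{k+1}<24\ep\lambda<h$, which is impossible. So one of the first two sets carries $F$ at cost $a_{k+1}$. This completes the induction and the proof.\qed

\subsection{Proof of Theorem \ref{order}}
We begin with three auxiliary choices.

First, choose smooth functions $\chi_k\co\Delta\to[0,1]$ that equal $1$ on $K_{k+1}$ and are supported in $K_k$. Put $\Phi=\ep_*(1+\sum_{k\geq0}\chi_k)$. Then $1/\Phi$ is continuous on $\Delta$, vanishes exactly on $K$, and is smooth elsewhere. We have $\Phi=\ep_*$ outside $K_0$, and $\Phi\leq\ep_*(k+2)\leq k+1$ on $K_k\setminus K_{k+1}$. Therefore
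\begin{equation}\label{incomb}
r\theta\in\Pi\qquad\text{whenever }\theta\in\Delta\text{ and }0\leq r<\Phi(\theta).
\end{equation}

Second, extend each $f\in C(K)$ to a continuous function $\tilde f$ on $\Delta$ as follows. On each gap of $K$, interpolate between the values at the two endpoints, using a fixed smooth monotone function that is constant near the ends of the gap. Beyond the extreme points of $K$, extend by constants. The map $f\mapsto\tilde f$ preserves order and commutes with adding constants. If $f$ is locally constant then $\tilde f$ is smooth.

Third, round the corners of the unit square to obtain a norm $\nu$ on $\R^2$ that is smooth away from the origin and invariant under changes of sign. Do this so that $\nu(a,b)\geq\max\{|a|,|b|\}$, with equality unless $\frac12<|a/b|<2$. On the first quadrant, $\nu$ is nondecreasing in each variable.

For $f\in C(K)$, $\theta\in\Delta$ and $r\geq0$, put
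\[ G_f(r\theta)=r\,\nu\big(e^{-\tilde f(\theta)},\,e^{-\min f}/\Phi(\theta)\big),\]
and define
\[ U_f=\big\{(z,z')\in\C^2\times\C^{n-2}\ \big|\ \nu\big(G_f(\mu(z)),\,e^{-\max f}\pi|z'|^2\big)<1\big\}.\]
The function that defines $U_f$ is continuous, invariant under the torus action, homogeneous of degree two, and positive away from the origin. So $U_f$ is a toric domain in $\cS_{2n}$. This function is nonincreasing in $f$, and it is multiplied by $e^{-c}$ when $f$ is replaced by $f+c$. This proves (i) and (ii).

Suppose that $f$ is locally constant. Near $K$, the norm in the definition of $G_f$ equals its first argument. Near any point with $z=0$ and $z'\neq0$, the norm in the definition of $U_f$ equals its second argument. So the defining function is smooth away from the origin, and (iv) follows from homogeneity.

For (iii), let $\iota\co U_f\times\C^m\to U_g\times\C^m$ be a symplectic embedding, and suppose that $f(\theta)>g(\theta)$ for some $\theta\in K$. By (i), we may rescale so that $\min g=0$. Choose $r$ with $e^{g(\theta)}<r<e^{f(\theta)}$ and put $v=r\theta$. Then $|v|=r>1$ and
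\[ G_f(v)=re^{-f(\theta)}<1<re^{-g(\theta)}=G_g(v).\]
Let $d=n-2+m$ and $Z=L(v)\times B^{2d}(r/2)$. On $Z$ we have $e^{-\max f}\pi|z'|^2\leq G_f(v)/2$, so $Z\subset U_f\times\C^m$.

By the extension after restriction principle \cite[Appendix A]{Sch}, a symplectic embedding of a star-shaped open set agrees on any compact subset with a compactly supported Hamiltonian diffeomorphism. Let $\psi$ be such a diffeomorphism that agrees with $\iota$ on $Z$. Then $\mu(\psi(Z))\subset\{G_g<1\}$. The set $\{G_g<1\}$ does not contain $v$, and it lies in $\Pi$ by (\ref{incomb}), because $\min g=0$. This contradicts Theorem \ref{meet}. Hence $f\leq g$.\qed

\begin{thebibliography}{DGRZ}
\bibitem[AI1]{AI1} T. Asano and Y. Ike, \emph{Persistence-like distance on Tamarkin's category and symplectic displacement energy}, J. Symplectic Geom. \textbf{18} (2020), 613--649.
\bibitem[AI2]{AI2} T. Asano and Y. Ike, \emph{Sheaf quantization and intersection of rational Lagrangian immersions}, Ann. Inst. Fourier \textbf{73} (2023).
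\bibitem[C]{C} S.-F. Chiu, \emph{Nonsqueezing property of contact balls}, Duke Math. J. \textbf{166} (2017), 605--655.
\bibitem[CH]{CH} D. Cristofaro-Gardiner and R. Hind, \emph{On the large-scale geometry of domains in an exact symplectic 4-manifold}, arXiv:2311.06421.
\bibitem[DGRZ]{DGRZ} J. Dardennes, J. Gutt, V. G. B. Ramos and J. Zhang, \emph{Coarse distance from dynamically convex to convex}, arXiv:2308.06604.
\bibitem[E]{E} Y. Eliashberg, \emph{New invariants of open symplectic and contact manifolds}, J. Amer. Math. Soc. \textbf{4} (1991), 513--520.
\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara and P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. \textbf{161} (2012), 201--245.
\bibitem[GS]{GS} S. Guillermou and P. Schapira, \emph{Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, in Homological Mirror Symmetry and Tropical Geometry, Springer, 2014; arXiv:1106.1576.
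\bibitem[GV]{GV} S. Guillermou and C. Viterbo, \emph{The singular support of sheaves is $\gamma$-coisotropic}, Geom. Funct. Anal. \textbf{34} (2024); arXiv:2203.12977.
\bibitem[HK]{HK} R. Hind and E. Kerman, \emph{New constraints on Lagrangian embeddings and the shape invariant}, arXiv:2602.10291.
\bibitem[HO]{HO} R. Hind and E. Opshtein, \emph{Squeezing Lagrangian tori in dimension 4}, Comment. Math. Helv. \textbf{95} (2020), 535--567.
\bibitem[HZ]{HZ} R. Hind and J. Zhang, \emph{The shape invariant and Banach--Mazur geometry}, arXiv:2611.40449.
\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.
\bibitem[RS]{RS} M. Robalo and P. Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. \textbf{54} (2018), 379--391.
\bibitem[Ru]{Ru} W. Rudin, \emph{Fourier Analysis on Groups}, Interscience, 1962.
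\bibitem[Sch]{Sch} F. Schlenk, \emph{Embedding Problems in Symplectic Geometry}, de Gruyter, 2005.
\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. \textbf{7} (1997), 1046--1095.
\bibitem[Si]{Si} J.-C. Sikorav, \emph{Rigidit\'e symplectique dans le cotangent de $T^n$}, Duke Math. J. \textbf{59} (1989), 759--763.
\bibitem[SZ]{SZ} V. Stojisavljevi\'c and J. Zhang, \emph{Persistence modules, symplectic Banach--Mazur distance and Riemannian metrics}, arXiv:1810.11151.
\bibitem[T]{T} D. Tamarkin, \emph{Microlocal condition for non-displaceability}, in Algebraic and Analytic Microlocal Analysis, Springer, 2018; arXiv:0809.1584.
\bibitem[U]{U} M. Usher, \emph{Symplectic Banach--Mazur distances between subsets of $\C^n$}, J. Topol. Anal. \textbf{14} (2022); arXiv:1811.00734.
\bibitem[Z]{Z} B. Zhang, \emph{Capacities from the Chiu--Tamarkin complex}, arXiv:2103.05143.
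\bibitem[ZZ]{ZZ} J. Zhang and A. Zhu, \emph{Geometry and dynamics on Liouville domains in $T^*\mathbb T^2$}, arXiv:2603.29253.
\end{thebibliography}
\end{document}
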